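\documentclass[a4paper,leqno,oneside]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\At}{A_{\mathrm{tor}}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bs}{\mathbf s}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
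\newcommand{\bx}{\mathbf x}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Kernels of pro-$p$ outer Galois representations]{The kernels of the pro-$p$ outer Galois representations of the once-punctured elliptic curves with $j$-invariant $0$ and $1728$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K$ be $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$, and let $E/K$ be an elliptic curve with complex multiplication by the integers of $K$. For every prime $p$, we prove that the pro-$p$ outer Galois representation of $E-\{0\}$ cuts out the compositum of $K(E[p^\infty])$ and the maximal pro-$p$ extension of the ray class field $K(p)$ unramified outside $p$. This removes all three hypotheses and the restrictions on $p$ from a theorem of Ishii, for the only two fields to which that theorem can apply. We also show that the Lie algebra of the depth filtration on the Galois group is free.
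\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a hyperbolic curve over a number field $F$, and let $p$ be a prime. The absolute Galois group $G_F$ acts, up to inner automorphisms, on the maximal pro-$p$ quotient of the geometric fundamental group of $X$. This gives the \emph{pro-$p$ outer Galois representation}
\[
\rho_{X,p}\colon G_F\to\Out\bigl(\pi_1(X_{\bar\Q})^{(p)}\bigr).
\]
Our subject is the field fixed by its kernel.

For $X=\mathbb P^1_\Q-\{0,1,\infty\}$, this field is a pro-$p$ extension of $\Q(\mu_p)$ unramified outside $p$, and Anderson and Ihara \cite{AI} asked whether it is the largest one. For odd regular $p$, Sharifi \cite{Sh} deduced a positive answer from the Deligne--Ihara conjecture, which is now a theorem of Hain--Matsumoto \cite{HM} and Brown \cite{Br1}.

Ishii found an analogue in genus one. Let $K$ be an imaginary quadratic field of class number one, $E/K$ an elliptic curve with complex multiplication by the integers of $K$, and $X=E-\{0\}$. Write $\Omega$ for the maximal pro-$p$ extension of the ray class field $K(p)$ unramified outside $p$.

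\begin{theorem}[Ishii {\cite[Theorem 2.14]{Is1}}]\label{thm:Ishii}
Suppose that $p\ge5$ splits in $K$, and that
\begin{enumerate}
\item $p$ does not divide the class number of $K(p)$,
\item $K(p^2)$ has exactly two primes above $p$,
\item the Lie algebra over $\Q_p$ of the weight filtration on $G_K$ is free on the generators predicted by \cite[Conjecture 2.3]{Is1}.
\end{enumerate}
Then the fixed field of $\Ker(\rho_{X,p})$ is $K(E[p])\cdot\Omega$.
\end{theorem}

In later work Ishii proved the generation part of (3), assuming that certain cohomology groups vanish. He also observed that (3) is false, because of Pollack's relations, unless $K$ is $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$ \cite[Theorem 1.2, Remark 1.9]{Is2}. Some primes that ramify in $K$ can be treated by reduction to genus zero \cite[\S2.3]{Is1}. We prove the conclusion of Theorem \ref{thm:Ishii} for the two remaining fields with no hypothesis.

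\begin{mainthm}\label{thm:A}
Let $K$ be $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$, and let $p$ be any prime. Then the fixed field of $\Ker(\rho_{X,p})$ is $K(E[p^\infty])\cdot\Omega$. For odd $p$, this field equals $K(E[p])\cdot\Omega$.
\end{mainthm}

We also determine how much of the fundamental group is needed to reach a given part of $\Omega$. Let $\Pi$ be the pro-$p$ geometric fundamental group of $X$, and $\Pi'=\Pi'(1)\supset\Pi'(2)\supset\cdots$ the descending central series of its commutator subgroup. The group $G_1=\Gal(\Omega/K(p^\infty))$ acts on $\Pi$ (see \S\ref{2.3}). Its \emph{depth filtration} consists of the kernels $D^k$ of the actions on $\Pi/\Pi'(k)$. Let $A=G_1^{\mathrm{ab}}$ be the $p$-ramified Iwasawa module, and $\At$ its torsion submodule over the Iwasawa algebra.

\begin{mainthm}\label{thm:B}
For $K$ and $p$ as in Theorem \ref{thm:A}, the graded Lie algebra $\bigoplus_k D^k/D^{k+1}$ of compact $\Z_p$-modules is free on $A/\At$ in degree one and $\At$ in degree two. Moreover, $D^{2k+1}$ fixes every nilpotent subextension of $\Omega/K(p^\infty)$ of class at most $k$.
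\end{mainthm}

\begin{remark}
(1) The theorems include inert primes, the primes $2$ and $3$, and irregular primes such as $37$, for which hypothesis (1) fails.

(2) We do not prove hypothesis (3) for these two fields; the proof avoids it. We also do not determine the kernel for the other seven fields of class number one. Section \ref{3} needs a root of unity of order at least four, and its main theorem is false without one, again because of Pollack's relations.
\end{remark}

Our strategy differs from that of Sharifi and Ishii. An element of $G_1$ has a leading term, which is a $p$-adic measure in several variables. Its action on $\Pi$ is computed from the moments of this measure by iterated Ihara brackets. A measure is determined by a $p$-adically dense set of moments, so we need not show that these brackets satisfy no relations. It is enough that there are finitely many defining relations once the depth and one of the two degrees are fixed. We prove this by complex analysis. The brackets are evaluated at configurations of points where one term dominates, an idea modelled on Deligne's $2$-adic and $3$-adic arguments for $\mathbb G_m-\mu_N$ \cite{De}.

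The module $\At$ is expected to vanish, but this is not known, and it is invisible in depth one. We detect it in depth two by showing that cup products of elliptic units span the relevant second cohomology groups. This is a generic elliptic form of a problem of McCallum and Sharifi \cite{MS}. The proof combines Kolyvagin's derivative classes with Manin relations for symbols of elliptic units. Such relations, and their use along the Euclidean algorithm, appear in \cite{Go2,SV,LSSW}.

Section \ref{2} describes the Galois action and states the main result in the form that we prove. Section \ref{3} contains the analytic argument, and Section \ref{4} completes the proof. The appendix establishes the properties of $\At$ that we need, including the vanishing of its $\mu$-invariant.

\section*{Notational conventions}

\subsection*{Profinite groups}
Subgroups are closed, and $H(k)$ is the $k$-th term of the descending central series of $H$. Tensor and exterior powers of compact modules are completed. For a profinite set $Y$, the module of $\Z_p$-valued measures on $Y$ is $\Z_p[[Y]]$.

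\subsection*{Number fields}
From now on $K$ is $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$. We write $O$ for its ring of integers, $W=O^\times$, $w=|W|\in\{4,6\}$, $O_p=O\otimes\Z_p$ and $K_p=K\otimes\Q_p$. The finite adeles of $K$ are $K_p\times\mathbb A^p$, with integral subring $\widehat O$. Put
\[
G=\Gal(\Omega/K),\qquad \Gamma=G/G_1,\qquad \Lambda=\Z_p[[\Gamma]].
\]
The group $\Gamma$ is the product of $\Z_p^2$ and a finite group of order prime to $p$. So $\Lambda$ is a product of regular local rings, its \emph{components}. The decomposition groups in $\Gamma$ of the primes above $p$ are open. With $p$-adic coefficients, $G$ has the same cohomology as the Galois group of the maximal extension of $K$ unramified outside $p$. The letter $\cE$ denotes a sufficiently large finite extension of $\Q_p$, with ring of integers $\cO$.

\subsection*{Elliptic curves}
We fix an isomorphism $E(\CC)\cong\CC/O$. The action on $T_pE=O_p$ identifies $\Gamma$ with $O_p^\times/W$. Let $\chi_1,\chi_2\colon O_p\to\cE$ be the two $\Z_p$-algebra homomorphisms. For $a\equiv b\bmod w$, we regard $\chi^{(a,b)}=\chi_1^a\chi_2^b$ as a character of $\Gamma$ and of $\Lambda$. The cyclotomic character is $\cyc=\chi^{(1,1)}$.

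\section{Preliminaries}\label{2}

\subsection{The fixed field}
We base $\Pi$ at a $K$-rational tangent vector at the origin, and let $z_0$ generate the corresponding inertia subgroup. The first lemma extends an observation in \cite[\S2.3]{Is1} to all primes.

\begin{lemma}\label{lem:field}
The fixed field of $\Ker(\rho_{X,p})$ is $K(E[p^\infty])\cdot\Omega^*$, for a field $K(p^\infty)\subset\Omega^*\subset\Omega$ that does not depend on $E$.
\end{lemma}
\begin{proof}
The group $W=\Aut(X)$ embeds in $\Out(\Pi)$ and commutes with the image of $\rho_{X,p}$. Let $\bar\rho$ be $\rho_{X,p}$ taken modulo $W$, and $\Omega^*$ the fixed field of its kernel. Twisting $E$ does not change $\bar\rho$. The action on $\Pi^{\mathrm{ab}}$ shows that $K(p^\infty)\subset\Omega^*$ and that $\Ker(\rho_{X,p})=\Ker(\bar\rho)\cap G_{K(E[p^\infty])}$.

The group $\Gal(\Omega^*/K(p^\infty))$ embeds in the group of outer automorphisms that fix the class of $z_0$ and act trivially on $\Pi^{\mathrm{ab}}$. The latter is a torsion-free pro-$p$ group \cite{NT,As}. Since $E$ has potentially good reduction, an inertia group outside $p$ has finite image in it, hence trivial image.
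\end{proof}

We may therefore twist $E$ so that some inertia group outside $p$ acts on $T_pE$ through all of $W$. We assume this until the appendix. Then $G_{K(E[p^\infty])}\to G_1$ is surjective.

\subsection{Measures attached to the Galois action}\label{2.2}
For a nonzero torsion point $P$, let $\theta(P)\in K(P)^\times\otimes\Q$ be the value of the Siegel function. We recall three standard properties (see \cite[II.2]{dS} and \cite[\S\S1, 15]{Ka}).
\begin{enumerate}
\item[($\theta1$)] If a function $g$ has divisor $\sum n_Q(Q)$ supported on torsion points, then $g(P)/\prod\theta(P-Q)^{n_Q}$ is independent of the torsion point $P$ outside the support.
\item[($\theta2$)] $\prod_{dQ=P}\theta(Q)=\theta(P)$ for every nonzero $d\in O$.
\item[($\theta3$)] For an integer $c>1$ prime to $6$, there is a function ${}_c\theta\in K(E)^\times$ with divisor $c^2(0)-E[c]$ and ${}_c\theta(P)=\theta(P)^{c^2}/\theta(cP)$.
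\end{enumerate}

Let $m\ge1$ be prime to $p$. Put $F_m=K(E[mp^\infty])$ and $T_m=\varprojlim_n O/mp^n$. Let $N_m$ be the kernel of the map from the pro-$p$ geometric fundamental group of $E-E[m]$ to $T_pE$; thus $N_1=\Pi'$. It is a free pro-$p$ group, namely the pro-$p$ fundamental group of the tower of curves $E-E[mp^n]$. The cusps of this tower form $T_m$, via $t\mapsto(t/mp^n)_n$, and $T_m$ acts on the tower by translation.

Translating the base point gives a tangential base point at each cusp $t$. Choose a path $\gamma_t$ to it, and let $z_t\in N_m$ be the resulting inertia generator. The transition maps multiply $H_1(E)$ by $p$ and $H_2(E)$ by $p^2$. Hence the $z_t$ identify $N_m^{\mathrm{ab}}$ with $\Z_p[[T_m]](1)$, and $N_m(2)/N_m(3)$ with the alternating part of $\Z_p[[T_m^2]](2)$.

For $\sigma\in G_{F_m}$, write $\sigma(\gamma_t)=c_t(\sigma)\gamma_t$, so that $\sigma(z_t)=c_t(\sigma)z_tc_t(\sigma)^{-1}$. Modulo $N_m(2)$, the map $t\mapsto c_t(\sigma)$ is a cocycle for translation. If this cocycle vanishes, $t\mapsto c_t(\sigma)$ is a cocycle with values in $N_m(2)/N_m(3)$. Since $T_m$ has dimension two, $H^i(T_m,\Z_p[[T_m^l]])=0$ for $i\le1$ and $l\ge1$. So there are unique measures $\mu_\sigma$ on $T_m$ and, when $\mu_\sigma=0$, $\nu_\sigma$ on $T_m^2$, such that
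\begin{equation}\label{eq:cocycle}
c_t(\sigma)\equiv([t]-1)\mu_\sigma \bmod N_m(2),\qquad c_t(\sigma)\equiv([t]-1)\nu_\sigma\bmod N_m(3).
\end{equation}
Both $\mu$ and $\nu$ are $G_K$-equivariant homomorphisms, and $\nu_\sigma$ is alternating. We fix a basis of $\Z_p(1)$ and write $\kappa_\sigma$ for the Kummer character at $\sigma$. For $m=1$, part (1) below is a form of Nakamura's formula \cite{Na}.

\begin{lemma}\label{lem:mu}\leavevmode
\begin{enumerate}
\item Up to a fixed sign, $\mu_\sigma(t+mp^nT_m)=\kappa_\sigma(\theta(t/mp^n))$ for $t\notin mp^nT_m$.
\item If $\mu_\sigma$ vanishes on $O_p^\times\times O/m$, it is supported on $\{0\}\times O/m$.
\item Put $r=\mu_\sigma\times\mu_{\sigma'}-\mu_{\sigma'}\times\mu_\sigma$. For every continuous function $\phi$ on $T_m^2$,
\[
\int\phi\,d\nu_{[\sigma,\sigma']}=\int\bigl(\phi(x+y,y)+\phi(x,x+y)-\phi(x,y)\bigr)\,dr.
\]
\end{enumerate}
\end{lemma}
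\begin{proof}
(1) A unit $g$ on $E-E[mp^n]$ defines a homomorphism $N_m\to\Z_p(1)$ that sends $z_t$ to the order of $g$ at $t$. Its value on $c_t(\sigma)c_{t'}(\sigma)^{-1}$ is $\pm\kappa_\sigma(g(t)/g(t'))$ if $t$ and $t'$ lie outside the divisor of $g$. Take $g$ with divisor a multiple of $(Q)-(Q')$, and use ($\theta1$). We find that the difference $\delta$ of the two sides of (1) has vanishing second differences on each ball not containing $0$. So on such a ball $\delta$ is a multiple of the Haar distribution. By ($\theta3$), with $c$ congruent to $1$ modulo the level of the ball, $(c^2-1)\delta$ is bounded there. Hence $\delta=0$.

(2) By (1) and ($\theta2$), the measure $\mu_\sigma$ is invariant away from $0$ under multiplication by generators of the primes above $p$. So it vanishes wherever the $O_p$-coordinate lies in $K_p^\times$. If $p=\pi\bar\pi$ splits, the two punctured axes remain. On each of them a power of $\pi$ or $\bar\pi$ generates an open group of units, and a bounded measure invariant under such a group is zero.

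(3) Write $\mu,\mu'$ for $\mu_\sigma,\mu_{\sigma'}$, and $c_t,c_t'$ for the two cocycles. On the graded Lie algebra of $N_m$, the operator $\sigma-1$ induces $d_\mu-\ad\mu$, where the derivation $d_\mu\colon z_t\mapsto[[t]\mu,z_t]$ commutes with translations. Therefore
\[
c_t([\sigma,\sigma'])=(d_\mu-\ad\mu)c_t'-(d_{\mu'}-\ad\mu')c_t+[c_t',c_t]=([t]-1)\bigl(d_\mu\mu'-d_{\mu'}\mu-[\mu,\mu']\bigr).
\]
The last factor is $\int([z_{x+y},z_y]+[z_x,z_{x+y}]-[z_x,z_y])\,d\mu(x)\,d\mu'(y)$.
\end{proof}

A function on $K_p\times\mathbb A^p$ has \emph{level $m$} if it is supported in $\widehat O$ and comes from a continuous function on $T_m$. Let $d\in K^\times$. If $\phi(x)$ and $\phi(dx)$ have level $m$ and support in $K_p^\times\times\mathbb A^p$, then ($\theta2$) gives
\begin{equation}\label{eq:scale}
\int\phi(x)\,d\mu_\sigma=\int\phi(dx)\,d\mu_\sigma .
\end{equation}
For the same reason, these integrals do not change when $m$ is replaced by a multiple.

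\subsection{Main result}\label{2.3}
Take $m=1$. Conjugation by $z_0$ has the measure $-\delta_0$, where $\delta_0$ is the Dirac measure. We compose the action of $\sigma\in G_{F_1}$ on $\Pi$ with a power of this conjugation so that $\mu_\sigma$ has total mass zero (compare \cite[(4.4)]{Na}). The centralizer of $z_0$ is $\langle z_0\rangle$. So the normalized action factors through $G_1$, and its kernel is $\Gal(\Omega/\Omega^*)$. For elements of $G_1$, we define $\mu$ and $\nu$ by \eqref{eq:cocycle} using this action.

An element of $D^k$ conjugates each $z_t$ by an element of $\Pi'(k)$. It follows that $[D^k,D^l]\subset D^{k+l}$. Define a $\Lambda$-linear map $j\colon A\to\Lambda$ by
\[
\psi(j(\sigma))=\int_{O_p^\times}\psi\cyc^{-1}\,d\mu_\sigma\qquad\text{for all characters $\psi$ of $\Gamma$}.
\]
Let $f\in\Lambda$ generate the characteristic ideal of $\At$.

\begin{proposition}\label{prp:Iw}\leavevmode
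\begin{enumerate}
\item $H_2(G_1,\Z_p)=0$. The module $A$ is finitely generated, has rank one on each component, and has no nonzero pseudo-null submodule. In particular $f\At=0$.
\item $\Ker j=\At$.
\item $\Lambda/f$ has no $p$-torsion, and $f$ is a unit if $p\le3$. For each $b$, only finitely many $a\ge0$ satisfy $\chi^{(a,b)}(f)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) is the weak Leopoldt theorem, which holds because $K(p^\infty)\supset\mu_{p^\infty}$, together with its standard consequences \cite{NQD}. For (2), let $\epsilon$ be a character of $\Gamma$ of finite order and conductor $p^n$, with $n$ large. By Kronecker's limit formula and $L(1,\epsilon)\neq0$, the $p$-unit $\sum_x\epsilon(x)\otimes\theta(x/p^n)$ is nonzero. Its Kummer character on $G_1$ is $\pm\cyc\epsilon\circ j$, which is therefore nonzero. So $j$ is nonzero on every component, and (2) follows from (1). Part (3) is proved in the appendix.
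\end{proof}

Put $M=A/\At$. Both $M$ and $\At$ have no $p$-torsion, so they are products of copies of $\Z_p$. Let $G_2\subset G_1$ be the inverse image of $\At$, and put $G_k=\prod_{i=1}^{k-1}[G_i,G_{k-i}]$ for $k\ge3$. By Lemma \ref{lem:mu}(2), $G_2=D^2$. Hence $G_k\subset D^k$ for all $k$. Since $H_2(G_1,\Z_p)=0$, there is an exact sequence of $\Lambda$-modules
\begin{equation}\label{eq:G2}
0\to\textstyle\bigwedge^2M\to G_2/G_3\to\At\to0 .
\end{equation}
Fix a continuous $\Z_p$-linear section $\tau\mapsto\tilde\tau$. Let $\mathcal L=\bigoplus\mathcal L_k$ be the free graded Lie algebra of compact $\Z_p$-modules on $M$ in degree one and $\At$ in degree two. The section gives surjections $\mathcal L_k\to G_k/G_{k+1}$.

\begin{theorem}\label{thm:main}
The map $\mathcal L_k\to D^k/D^{k+1}$ is injective for every $k$.
\end{theorem}

By induction on $k$, this implies that $G_k=D^k$ and $\mathcal L_k\cong D^k/D^{k+1}$. Since $G_{2k+1}\subset G_1(k+1)$, Theorem \ref{thm:B} follows. In particular $\bigcap D^k=1$, so $\Omega^*=\Omega$. This gives Theorem \ref{thm:A}; its last sentence holds because $W$ injects into $(O/p)^\times$ for odd $p$.

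\section{Relations among derivations}\label{3}

In this section the coefficients are complex numbers. Theorem \ref{thm:rel} then holds over every field that embeds in $\CC$, such as $\cE$.

\subsection{The polynomial model}\label{3.1}
We use the usual polynomial model of the depth-graded Ihara action; see \cite{Go1,Br2}. Let $R=\CC\langle x,y,z\rangle/(xy-yx)$, and let $R_l$ be its part of degree $l$ in $z$. Put $\bs_i=(s_i,h_i)$. We identify $R_l$ with $\CC[\bs_0,\dots,\bs_l]$ by
\[
x^{a_0}y^{b_0}z\,x^{a_1}y^{b_1}z\cdots z\,x^{a_l}y^{b_l}\mapsto\prod s_i^{a_i}h_i^{b_i}.
\]
A boldface variable always denotes such a pair, and the same letter in italics denotes its first coordinate. The group $W$ acts by $\zeta\bs=(\zeta s,\zeta^{-1}h)$.

The \emph{letters of depth one} are the polynomials $(s_1-s_0)^a(h_1-h_0)^b$ with $a\equiv b\bmod w$. We also fix a set of \emph{letters of depth two}. These are bihomogeneous elements of $R_2$ which are alternating in $\bs_0,\bs_1,\bs_2$ and invariant under simultaneous translation and under $W$. We assume that there are finitely many of them in each $h$-degree.

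Let $T$ be the free associative algebra on all the letters. It is graded by depth, $s$-degree and $h$-degree, and $T_l$ denotes its part of depth $l$. For a letter $\psi$, let $\partial_\psi$ be the derivation of $R$ given by
\[
\partial_\psi x=\partial_\psi y=0,\qquad\partial_\psi z=[\psi,z].
\]
This defines an algebra homomorphism $T\to\End(R)$, $F\mapsto\partial_F$. Let $\cK$ be its kernel.

\begin{theorem}\label{thm:rel}
For all $k$ and $b$ there is an $a_0$ with the following property. If a word of depth $k$ and $h$-degree $b$ occurs in an element of $\cK$, then it contains a letter of $s$-degree at most $a_0$.
\end{theorem}

For $F\in T_l$ put $\B F=\partial_Fz$. We write its variables as $(\bs_0;\bs_1,\dots,\bs_l;\bs_{l+1})$, and call $\bs_1,\dots,\bs_l$ the \emph{inner points}. The polynomial $\B F$ is invariant under simultaneous translation and under $W$.

For a word $F$, it is computed by the following \emph{deletion rule}. Read the letters from left to right. A letter $\psi$ of depth $d$ deletes $d$ consecutive remaining inner points $\bu$ and contributes the factor $\psi(\ba,\bu)-\psi(\bb,\bu)$, where $\ba$ and $\bb$ are their left and right neighbours at that moment. Then sum over all choices. This is the Leibniz rule, combined with the cyclic invariance of $\psi$.

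Let $\Delta$ be the coproduct on $T$ for which the letters are primitive, and let $\Delta_i\colon T_l\to T_i\otimes T_{l-i}$ be its components. Put $\Theta_iF=(\B\otimes\B)\Delta_iF$.

\begin{lemma}\label{lem:ident}
Let $F\in T_l$ with $l>0$. Then
\begin{enumerate}
\item $\B F(\ba;\bu;\ba)=0$;
\item $\B F(\ba;\bu;\mathbf c)=\sum_{i=0}^l\Theta_iF(\ba;\bu_1,\dots,\bu_i;\bb\mid\bb;\bu_{i+1},\dots,\bu_l;\mathbf c)$;
\item $\Theta_iF(\ba;\bu';\bb\mid\ba;\bu'';\bb)$ is the sum of $\B F(\ba;\bu;\bb)$ over the shuffles $\bu$ of $\bu'$ and $\bu''$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the free algebra on primitive symbols $Z_\bu$, indexed by a finite set of points. For a letter $\psi$ of depth $d$, the element $Z_\psi(\ba)=\sum\psi(\ba,\bu_1,\dots,\bu_d)Z_{\bu_1}\cdots Z_{\bu_d}$ is primitive. Let $d_\psi$ be the derivation $Z_\bu\mapsto[Z_\bu,Z_\psi(\bu)]$, and put
\[
t_\psi^{\ba\bb}(g)=d_\psi g+Z_\psi(\ba)g-gZ_\psi(\bb).
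\]
By the deletion rule, $\B F(\ba;\bu;\bb)$ is the coefficient of $Z_{\bu_1}\cdots Z_{\bu_l}$ in $t_F^{\ba\bb}(1)$. Now $t_\psi^{\ba\ba}(1)=0$, we have $t_\psi^{\ba\mathbf c}(gg')=t_\psi^{\ba\bb}(g)g'+g\,t_\psi^{\bb\mathbf c}(g')$, and $t_\psi^{\ba\bb}$ is a coderivation. These three facts give (1), (2) and (3).
\end{proof}

We regard an element of $T_l$ of bounded $h$-degree as a vector-valued polynomial in $\bu_1,\dots,\bu_l$, as follows. A word occupies $l$ positions. The names and positions of its letters of depth two specify one of finitely many components. Its letters of depth one give a monomial in the variables of the other positions. This polynomial is $W$-invariant in each variable separately. By the deletion rule, $\B F$ is a finite sum of fixed polynomials times components of $F$, evaluated at differences between an inner point and another point.

\subsection{Exponential growth rates}\label{3.2}
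Fix integers $a_n\to\infty$. We consider sequences $g=(g_n)$ of polynomials in several boldface variables, with values in a fixed finite-dimensional space and of bounded degree in the second coordinates. By taking coefficients, we view $g_n$ as a vector-valued polynomial in the first coordinates $u$. We assume that $a_n^{-1}\log|g_n|$ is locally bounded above, uniformly in $n$. Put
\[
\varrho_g(u)=\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac1{a_n}\log\sup_{|u'-u|<\varepsilon}|g_n(u')| .
\]
By Hartogs' lemma, this is the upper regularization of $\limsup a_n^{-1}\log|g_n|$. So it is plurisubharmonic, where we allow the constant $-\infty$. We have $\varrho_{g+g'}\le\max(\varrho_g,\varrho_{g'})$, and $\varrho_{g\circ L}\le\varrho_g\circ L$ for a linear substitution $L$.

We call $g$ \emph{tame} at $u$ if $\varrho_g(u)\le0$, and \emph{small} at $u$ if $\varrho_g(u)<0$. A sequence that is small on a compact set decays exponentially in $a_n$, uniformly near that set. Suppose that $g$ is tame on a connected open subset of an affine subspace and small at one of its points. Then, by the maximum principle, it is small on the whole subset.

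Put
\[
D=\bigcup_{\zeta\in W}\{|u-\zeta|\le1\},\qquad\cC=\{1+e^{i\varphi}:|\varphi|<2\pi/w\},\qquad r_0=2\cos(\pi/w)>1 .
\]
The boundary of $D$ consists of the arcs $\zeta\cC$ and the \emph{corners} $\zeta(1+e^{2\pi i/w})$. The interior $D^\circ$ contains the disc $|u|<r_0$, and it contains $tD$ for $0\le t<1$. Let $D^*=D-W\cC$ be the union of $D^\circ$ and the corners.

\begin{lemma}\label{lem:D}
Let $\alpha$ be a corner, and let $q$ be subharmonic on $\CC$.
\begin{enumerate}
\item If $v,v'\in\cC$, then $v-v'\in D^\circ$.
\item If $q\le0$ on $D$, then $q(u)\le C|u-\alpha|^{5/4}$ near $\alpha$, for some $C$.
\item Suppose that $q$ satisfies such a bound, and is negative on an open disc whose boundary contains $\alpha$. Then $q(\alpha)<0$.
\end{enumerate}
In particular, if $q\le0$ on $D$ and $q(0)<0$, then $q<0$ on $D^*$.
\end{lemma}
\begin{proof}
(1) If $w=6$, then $|v-v'|<\sqrt3=r_0$. If $w=4$, write $v-v'=2i\sin(\beta)e^{i\beta'}$ with $\beta=(\varphi-\varphi')/2$ and $\beta'=(\varphi+\varphi')/2$. Since $|\beta|+|\beta'|<\pi/2$, we have $|\sin\beta|<\cos\beta'$. So $v-v'$ is zero or lies in one of the discs $|u\pm i|<1$.

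(2) The complement of $D$ has angle $\pi/2$ or $2\pi/3$ at $\alpha$. Near $\alpha$ it therefore lies in the sector $|\arg(u/\alpha-1)|\le3\pi/8$, whose sides lie in $D$. On this sector the harmonic function $\operatorname{Re}\,(u/\alpha-1)^{5/4}$ is comparable to $|u-\alpha|^{5/4}$. Apply the maximum principle on a truncated sector.

(3) Comparison with a logarithm on an annulus shows that $q$ is at most a negative multiple of the distance to the boundary, throughout the disc. So the mean of $q$ on $|u-\alpha|=r$ is at most $Cr^{5/4}-cr$ with $c>0$. This is negative for small $r$.
\end{proof}

The segment $\Sigma=\{\frac12+it:|t|\le\frac12\tan(\pi/w)\}$ is a side of the Voronoi cell $\mathcal V$ of the lattice $O\subset\CC$. Write $\mathbf 1=(1,1)$. We need a quantitative form of Liouville's theorem.

\begin{lemma}\label{lem:Liou}
Given $\varepsilon>0$ and $b$, there is a constant $C$ such that every polynomial $\phi(\bu)$ of $h$-degree at most $b$ satisfies
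\[
\sup_{u\in\mathcal V}|\phi(\bu)-\phi(\mathbf 0)|\le C\max_{\zeta\in W}\ \sup_{\operatorname{dist}(u,\Sigma)<\varepsilon}|\phi(\zeta\bu)-\phi(\zeta\bu-\zeta\mathbf 1)| .
\]
\end{lemma}
\begin{proof}
Otherwise there is a sequence with $\phi(\mathbf 0)=0$, with left side $1$, and with the maximum on the right tending to $0$. Every point near $\mathcal V$ is carried into $\mathcal V$ by at most two unit translations across sides. So the sequence is bounded on a neighbourhood of $\mathcal V$, and Montel's theorem gives a nonzero limit $\phi$. This limit extends to an entire function, polynomial in $h$ and invariant under translation by $(\omega,\bar\omega)$ for all $\omega\in O$.

Its leading coefficient in $h$ is then a constant $c\neq0$. Its degree $d$ is positive, because $\phi(\mathbf 0)=0$. The next coefficient satisfies $\phi_{d-1}(u+\omega)-\phi_{d-1}(u)=-dc\,\bar\omega$. Its derivative is constant by Liouville's theorem, so $\bar\omega$ is proportional to $\omega$ on $O$. This is a contradiction.
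\end{proof}

The next lemma recovers $\B P$ from its values at a single pair of end points whose difference lies on the boundary of $D$.

\begin{lemma}\label{lem:block}
Let $l>0$, and let $P$ be a sequence of elements of $T_l$ whose coefficients are polynomials in parameters $\bv,\mathbf y$. Fix $v\in\cC$ and $y$, and take all growth rates with the parameters at $(v,y)$. Suppose that $P$ is tame on $D^l$ and that $\B P(\mathbf 0;\bu;\bv)$ is small at $u=(1,\dots,1)$. Then $\B P(\ba;\bu;\bb)$ is small at the origin.
\end{lemma}
\begin{proof}
We use induction on $l$. Let $0<i<l$. By Lemma \ref{lem:ident}(3), $\Theta_iP(\mathbf 0;\bu';\bv\mid\mathbf 0;\bu'';\bv)$ is small where all inner points are $1$. The sequence $\Delta_iP$ is tame on $D^l$, and $0$, $1$, $1-v$ lie in $D$. So the induction hypothesis applies to each factor in turn, with the variables of the other factor as extra parameters. Thus $\Theta_iP$ is small at the origin. By the maximum principle, it is small wherever, in each factor, every inner point is at distance less than $r_0$ from all the other points.

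Put $\phi(\bx)=\B P(\mathbf 0;\bu;\bx)$ and $\phi^\flat(\bx)=\phi(\bx)-\phi(\bx-\bv)$. We consider these at $u=0$. Lemma \ref{lem:ident}(2) gives
\[
\phi^\flat(\bx)=\B P(\bx-\bv;\bu;\bx)+\sum_{0<i<l}\Theta_iP(\mathbf 0;\bu_1,\dots,\bu_i;\bx-\bv\mid\bx-\bv;\bu_{i+1},\dots,\bu_l;\bx).
\]
At $x=v-1$, the first term is small by the hypothesis and translation invariance. The other terms are small there because $|x|=|x-v|=1$. Since $\phi$ is tame for $x\in D$, it follows that $\phi^\flat$ is small on the connected component of $D^\circ\cap(v+D^\circ)$ that contains $v-1$.

This component contains the lens where $|x|<r_0$ and $|x-v|<r_0$. On $v\Sigma$, both $|x|$ and $|x-v|$ are at most $|v|/r_0$. So the lens contains $v\Sigma$, unless $w=4$ and $v=2$. In that case the component contains the disc $|x-1|<1$, and only the end points $1\pm i$ of $v\Sigma$ remain. They are corners of both $D$ and $2+D$. Apply Lemma \ref{lem:D}(2) to $\varrho_\phi$, and then Lemma \ref{lem:D}(3) to $\varrho_{\phi^\flat}$. This shows that $\phi^\flat$ is small at these two points as well.

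So in every case $\phi^\flat$ decays exponentially, uniformly for $x$ near $v\Sigma$ and $u$ near $0$. By the $W$-invariance of $\B P$, the same holds for $\phi(\zeta\bx)-\phi(\zeta\bx-\zeta\bv)$. For $\bv=(v',h')$ with $v'$ near $v$ and $|h'|=1$, apply Lemma \ref{lem:Liou} to $(x,h)\mapsto\phi(v'x,h'h)$. Since $\phi(\mathbf 0)=0$ by Lemma \ref{lem:ident}(1), the sequence $\phi$ is small at $x=0$. Translation invariance completes the proof.
\end{proof}

\begin{corollary}\label{cor:ker}
$\Ker\B=\cK$.
\end{corollary}
\begin{proof}
Suppose that $\B F=0$. Apply $\B$ to each factor of a component of an iterated coproduct of $F$. By Lemma \ref{lem:ident}(3), the result vanishes when every factor has end points $\mathbf 0,\bv$. Apply Lemma \ref{lem:block} to constant sequences, one factor at a time. It shows that the result is small at the origin when all variables are independent, so it is zero. The Leibniz rule now gives $\partial_F=0$. The other inclusion is clear.
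\end{proof}

\subsection{Finiteness of relations}
Order the letters, and order the words of each tridegree lexicographically. Call a word \emph{reduced} if it is not the largest word of a nonzero homogeneous element of $\cK$. The reduced words form a basis of $T/\cK$, and their factors (consecutive subwords) are reduced. Call a word \emph{almost reduced} if all its proper factors are reduced. We write $\|\cdot\|$ for the largest absolute value of a coefficient.

\begin{proposition}\label{prp:est}
For all $k\ge1$ and $b$ there are constants $c$ and $a_0$ with the following property. If $F$ is a combination of almost reduced words of depth $k$, $h$-degree $b$ and $s$-degree $a>a_0$, then $\|F\|\le c^a\|\B F\|$.
\end{proposition}
\begin{proof}
We use induction on $k$. For combinations of reduced words of depth $l<k$ and $h$-degree at most $b$, the induction hypothesis and Corollary \ref{cor:ker} give $\|F\|\le c^{a+1}\|\B F\|$ in every $s$-degree $a$. Applying Cauchy's estimates to homogeneous parts, we deduce:
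\begin{itemize}
\item[$(*)$] If $P$ is a sequence of such combinations, depending on parameters, and $\B P$ is small at the origin, then $P$ is small at the origin.
\end{itemize}

Suppose that the proposition fails for $k$. Then there are $F_n$ of degrees $a_n\to\infty$ with $\|\B F_n\|<n^{-a_n}\|F_n\|$. Scale them so that $\sup_{D^k}|F_n|=1$. Then $\B F$ is small everywhere. The components of $F_n$ are homogeneous of degree $a_n-O(1)$, so $F$ is tame on $D^k$ and small at the origin. We shall prove the following for every $J\subset\{1,\dots,k\}$:
\begin{itemize}
\item[$S(J)$] $F$ is small at every point with $u_i\in W\cC$ for $i\in J$ and $u_i\in D^*$ for $i\notin J$.
\end{itemize}
Then $F$ is small on the compact set $D^k$, which contradicts the scaling.

We argue by induction on $|J|$ and, for fixed $|J|$, by descending induction on the sum of the elements of $J$. Write $J=\{j_1<\dots<j_r\}$. By $W$-invariance and the last assertion of Lemma \ref{lem:D}, it suffices to treat the points with $u_{j_i}=v_i\in\cC$ and all other coordinates $0$. This settles $J=\emptyset$, so let $r\ge1$.

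Let $F^J$ be the part of $F$ that has letters of depth one at all positions in $J$. Every other component is independent of some $u_{j_i}$, so it is small at our point by induction. The positions in $J$ cut each word of $F^J$ into $r+1$ \emph{blocks}. These are reduced words of depth less than $k$, possibly empty.

Consider $\B F$ with $\bs_0=\mathbf 0$, at the point where $s_{j_i}=v_i$ and all the other $s_i$, including $s_{k+1}$, equal $1$. By Lemma \ref{lem:D}(1), all differences of these points lie in $D^\circ$, except those between $s_0$ and an $s_{j_i}$. A term of the deletion rule that uses fewer than $r$ of the exceptional differences as arguments of $F$ is small by induction.

In any other term, each $\bs_{j_i}$ is deleted by a letter of depth one when its left neighbour is $\bs_0$. All inner points to its left have then been deleted, so this letter has position $j_i'\ge j_i$. If some $j_i'>j_i$, the term is small by the descending induction. In the terms that remain, the points are deleted block by block. Their sum is obtained from $F^J$ by putting $\bu_{j_i}=\bs_{j_i}$, applying $\B(\mathbf 0;\,\cdot\,;\bs_{j_i})$ to the $i$-th block for $i\le r$, and applying $\B(\mathbf 0;\,\cdot\,;\bs_{k+1})$ to the last block. This sum is therefore small at our configuration.

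We now remove the operators $\B$ from the nonempty blocks one at a time, treating all other variables as parameters. For a block with $i\le r$, Lemma \ref{lem:block} gives smallness when the variables of that operator are at the origin. For the last block the maximum principle gives the same conclusion, since its points are at distance at most $1$ from each other. In both cases $(*)$ then removes $\B$. The required tameness holds at each step, because every argument of $F$ lies in $D$. At the end, $F^J$ is small at the point with $u_{j_i}=v_i$ and all other coordinates $0$. This proves $S(J)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rel}]
For each word that is almost reduced but not reduced, subtract from it its expansion in reduced words modulo $\cK$. These differences generate the ideal $\cK$, since they allow every word to be rewritten in reduced words. Each is a nonzero combination of almost reduced words killed by $\B$. By Proposition \ref{prp:est}, those of depth at most $k$ and $h$-degree at most $b$ have bounded $s$-degree. The theorem follows.
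\end{proof}

\section{Proof of main result}\label{4}

\subsection{Cup products of elliptic units}
Let $\Gamma$ act diagonally on $\Lambda\hot\Lambda$. For $\tau\in\At$, the element $f\tilde\tau$ lies in $\bigwedge^2M\subset M\hot M$ by \eqref{eq:G2}. Let $r(\tau)\in\Lambda\hot\Lambda$ be its image under $j\otimes j$.

\begin{proposition}\label{prp:pole}
The $\Lambda$-linear map $\At\to(\Lambda\hot\Lambda)/f$ induced by $r$ is injective.
\end{proposition}

The proof occupies this subsection. By Proposition \ref{prp:Iw}(3), we may assume that $p\ge5$. Suppose that the kernel is nonzero. By Proposition \ref{prp:Iw}(1), it contains an element $\tau$ whose annihilator is a prime $\mathfrak P=(f_0)$ of height one. Cancelling $f/f_0$ gives
\begin{equation}\label{eq:f0}
(j\otimes j)(f_0\tilde\tau)\in f_0(\Lambda\hot\Lambda).
\end{equation}

\subsubsection*{Choice of a character}
Since $p\notin\mathfrak P$, uncountably many characters $\chi$ of $\Gamma$ kill $\mathfrak P$. An element outside $\mathfrak P$ is killed by only finitely many of them. If $\epsilon$ has finite order and is nontrivial on the decomposition groups above $p$, then Kummer theory and the unit theorem give
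\begin{equation}\label{eq:Dir}
\dim\Hom_\Gamma(A,\cE(\cyc\epsilon))=\dim H^1(G,\cE(\cyc\epsilon))=1 .
\end{equation}
For a character that kills $\mathfrak P$, the first dimension is at least two. So $\mathfrak P$ contains no element $\gamma-\cyc(\gamma)$ with $\gamma\in\Gamma$ of infinite order. Indeed, such a prime would be killed by infinitely many characters $\cyc\epsilon$.

Let $M_m$ be the module of measures $\mu_\sigma$ of level $m$, for $\sigma\in G_{F_m}$. By Lemma \ref{lem:mu}(2), it is finitely generated over $\Z_p[[\Gal(F_m/K)]]$, and its torsion has finite rank over $\Z_p$. Write $\Tor_i(N,\chi)=\Tor_i(N,\cO(\chi))[1/p]$ and $N_\chi=\Tor_0(N,\chi)$. After inverting $p$, our Iwasawa algebras are regular of dimension two. By excluding countably many characters, we can therefore choose $\chi$, killing $\mathfrak P$, with the following properties.
\begin{enumerate}
\item[(a)] The character $\eta=\cyc\chi^{-1}$ is nontrivial on the Frobenius element of every prime outside $p$, and has infinite order on $\Ker\cyc$.
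\item[(b)] $\Tor_i(M,\chi)=\Tor_i(M_m,\chi)=0$ for all $i>0$ and all $m$.
\item[(c)] $\Tor_2(\At/\Lambda\tau,\chi)=0$.
\end{enumerate}

Write $H_2(-)$ for $H_2(-,\cO(\chi^{-1}))[1/p]$, so that $H_2(G)$ is dual to $H^2(G,\cE(\chi))$. Since $\chi\ne1$, the Hochschild--Serre spectral sequence and (b) give
\[
H_2(G)\cong\Tor_1(A,\chi)\cong\Tor_1(\At,\chi),\qquad H_2(G/G_2)\cong(\textstyle\bigwedge^2M)_\chi .
\]
Let $Z$ be the kernel of $H_2(G)\to(\bigwedge^2M)_\chi\to(\Lambda\hot\Lambda)_\chi$. We claim that it suffices to prove $Z=0$.

Indeed, $H_2(G)$ and the connecting map of \eqref{eq:G2} have the same image in $(\bigwedge^2M)_\chi$, namely the kernel of the map to $(G_2/G_3)_\chi$. If $Z=0$, a count of dimensions shows that $\Tor_1(\At,\chi)\to(\Lambda\hot\Lambda)_\chi$ is injective. By (c), this map is then nonzero on the line $\Tor_1(\Lambda\tau,\chi)$. But the image of that line is spanned by $(j\otimes j)(f_0\tilde\tau)$, which vanishes at $\chi$ by \eqref{eq:f0}.

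\subsubsection*{Removing an auxiliary prime}
Fix $c>1$ prime to $6p$. Let $\lambda$ be $1$ or a prime element of $O$ not dividing $6cp$, and let $K[\lambda]$ be the maximal $p$-extension of $K$ in $K(\lambda)$. The values of ${}_c\theta$ form the Euler system of elliptic units. For each character $\psi$ of $\Gamma$, twisting the norms of ${}_c\theta(1/\lambda p^n)$ gives classes
\[
z_\lambda(\psi)\in H^1(K[\lambda],\cO(\psi)),\qquad z(\psi)=z_1(\psi),\qquad\cor z_\lambda(\psi)=\bigl(1-\psi\cyc^{-1}(\mathrm{Fr}_\lambda)\bigr)z(\psi)\quad(\lambda\neq1);
\]
see \cite[Chapters III and VI]{Ru2}. By Lemma \ref{lem:mu}(1) and ($\theta3$), the restriction of $z_\lambda(\psi)$ to $G_{F_m}$, for $\lambda\mid m$, has the form
\[
\sigma\mapsto\int(\psi\cyc^{-1}1_{O_p^\times})\otimes\phi_\lambda\,d\mu_\sigma ,
\]
where $\phi_\lambda$ is a function on $O/\lambda$ supported on the units. For $\lambda=1$ this is a nonzero constant times $(c^2-\cyc\psi^{-1}(c))\,\psi(j(\sigma))$.

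Allowing ramification at a further prime $\mathfrak q$ gives an injection on $H^2(-,\cO(\chi))$ whose cokernel is killed by $\eta(\mathrm{Fr}_{\mathfrak q})-1$. This follows from (a) and the localization sequence. So with coefficients in $\cE(\chi)$ we may identify all these groups.

\begin{lemma}\label{lem:norm}
Let $\psi\psi'=\chi$ and $\gamma\in\Gal(K[\lambda]/K)$. Every $\ell\in Z$ kills $\cor(\gamma z_\lambda(\psi)\cup z_\lambda(\psi'))$.
\end{lemma}
\begin{proof}
We work at a level $m$ divisible enough for the finitely many functions below. Let $\mathcal G$ be the Galois group of the maximal extension of $K$ unramified outside a sufficiently large finite set. Let $Q$ be its quotient by the kernel of $\sigma\mapsto\mu_\sigma$. By (b), $H_2(Q)\cong(\bigwedge^2M_m)_\chi$.

Call a function $\phi$ on $T_m^2$ \emph{homogeneous} if $\phi(ux,uy)=\chi\cyc^{-2}(u)\phi(x,y)$ for all units $u$. For such a $\phi$, let $\langle\phi\rangle$ be its integral against the image of $\ell$ in $H_2(Q)$. The map $\sigma\mapsto\int\phi\,d\nu_\sigma$ is a $\chi$-equivariant homomorphism on $\Ker(\mathcal G\to Q)$. So the five-term exact sequence and Lemma \ref{lem:mu}(3) give
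\begin{equation}\label{eq:Manin}
\langle\phi(x,y)\rangle=\langle\phi(x+y,y)\rangle+\langle\phi(x,x+y)\rangle .
\end{equation}
Since $\ell\in Z$, we have $\langle\phi\rangle=0$ if $\phi$ has level one and support in $(O_p^\times)^2$. By \eqref{eq:scale}, the same holds if $\phi$ has level one and compact support in $(K_p^\times)^2$.

The class in the lemma is inflated from $Q$. The value of $\ell$ on it is therefore $\langle\phi_p\otimes\phi^p\rangle$. Here $\phi_p$ is a homogeneous function supported on $(O_p^\times)^2$, and $\phi^p$ is a function on $((O/\lambda)^\times)^2$ invariant under simultaneous scaling. Such a $\phi^p$ is a linear combination of the characteristic functions $1_L$ of the closures in $(\mathbb A^p)^2$ of lattices $\lambda O^2\subset L\subset O^2$. By \eqref{eq:scale}, we may replace $\phi_p(x,y)$ by $\phi_p(p^{-n}x,y)$, where $p^n\equiv1\bmod\lambda$ and $n$ is as large as we wish. It remains to show that $\langle\phi\rangle=0$ for $\phi=\phi_p\otimes1_L$.

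Since $O$ is Euclidean, there are pairwise independent vectors $e_0,\dots,e_t$ such that $e_0$ and $e_t$ lie on the two coordinate axes and each pair $(e_i,e_{i+1})$ is a basis of $L$. For large $n$, every point in the support of $\phi_p$ has coordinates in $K_p^\times$ with respect to every basis $(e_i,e_{i'})$. For such a basis put
\[
[e,e']=\langle(x,y)\mapsto\phi(xe+ye')\rangle ,
\]
after rescaling $e$ and $e'$ so that the function has level $m$. By \eqref{eq:scale}, this depends only on the two lines. So \eqref{eq:Manin} gives $[e,e'']=[e,e']+[e',e'']$ for three distinct lines, and hence
\[
\langle\phi\rangle=[e_0,e_t]=\sum_i[e_i,e_{i+1}].
\]
Each term on the right comes from a function of level one, so it vanishes.
\end{proof}

\subsubsection*{Kolyvagin's argument}
Consider the characters $\epsilon$ of finite order, nontrivial on the decomposition groups above $p$, for which $z(\cyc\epsilon)$ and $z(\eta^{-1}\epsilon^{-1})$ are nonzero on $G_1$. They are Zariski dense in every component, by Proposition \ref{prp:Iw}(2). Let $C\subset H^2(G,\cE(\chi))$ be the span of the classes $z(\cyc\epsilon)\cup z(\eta^{-1}\epsilon^{-1})$ for these $\epsilon$. By density, $Z$ is the annihilator of $C$. In particular, the classes in Lemma \ref{lem:norm} lie in $C$. The next lemma gives $Z=0$ and completes the proof of Proposition \ref{prp:pole}.

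\begin{lemma}
$C=H^2(G,\cE(\chi))$.
\end{lemma}
\begin{proof}
Choose $\epsilon_1,\dots,\epsilon_t$ as above, with $t\ge1$, such that the classes $z(\psi_i)\cup z(\psi_i')$ span $C$. Here $\psi_i=\cyc\epsilon_i$ and $\psi_i'=\chi\psi_i^{-1}$. The classes $z(\psi_i')$ define an extension
\[
0\to\cO(\chi)\to V\to\textstyle\bigoplus_i\cO(\psi_i)\to0 .
\]
By \eqref{eq:Dir}, the image of its connecting map in $H^2(G,\cE(\chi))$ is $C$. So it suffices to show that $H^2(G,V[1/p])=0$. Suppose not. The local groups $H^2$ above $p$ vanish. By Poitou--Tate duality, there is then a non-torsion class $\tilde y\in H^1(G,V^*(1))$ that is trivial at the primes above $p$.

In a basis of $V^*(1)$ adapted to the extension, write
\[
ge_0=\eta(g)e_0+\sum b_i(g)e_i,\qquad ge_i=\epsilon_i(g)^{-1}e_i,\qquad\tilde y(g)=y(g)e_0+\sum c_i(g)e_i .
\]
The homomorphism $y|_{G_1}$ is nonzero. Otherwise $\tilde y$ would come, after inverting $p$, from an everywhere unramified class in $\bigoplus H^1(G,\cE(\epsilon_i^{-1}))$, contrary to the finiteness of class groups. Also $b_1|_{G_1}\ne0$, by the choice of $\epsilon_1$. These two homomorphisms transform by the distinct characters $\eta$ and $\eta^{-1}\epsilon_1^{-1}$, so they are linearly independent. Hence some commutator $h=[h_1,h_2]$ in $G_1$ satisfies
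\[
c_1(h)=b_1(h_1)y(h_2)-b_1(h_2)y(h_1)\ne0 .
\]
By (a), we can choose $g\in G$ in the kernel of $\cyc$ and of all the $\epsilon_i$, with $e:=\eta(g)-1\neq0$ and $z(\psi_1)(g)\ne0$. Replacing $g$ by $hg$ if necessary, we also arrange that $d_1\ne0$, where $d_i=e\,c_i(g)-y(g)b_i(g)$. Note that
\begin{equation}\label{eq:coinv}
e\,\tilde y(g)\equiv\sum d_ie_i\pmod{(g-1)V^*(1)}.
\end{equation}

Let $n$ be large. By Chebotarev's theorem, choose $\lambda$ whose Frobenius element agrees with $g$ on $\mu_{p^n}$, on $V/p^n$, and on the cocycles $\tilde y$ and $z(\psi_1)$ modulo $p^n$. Let $\iota$ be a generator of tame inertia at $\lambda$, and let $D_\lambda\in\Z[\Gal(K[\lambda]/K)]$ be Kolyvagin's derivative operator. By \cite[Chapter IV, Lemma 4.13, Theorems 5.1 and 5.4]{Ru2}, there is a class $\kappa\in H^1(K,\cO(\psi_1)/p^n)$ with three properties. It is unramified outside $p\lambda$. It restricts to $D_\lambda z_\lambda(\psi_1)$. Its value $\kappa(\iota)$ is a unit times $z(\psi_1)(g)$.

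Put $\xi=\cor(D_\lambda z_\lambda(\psi_1)\cup z_\lambda(\psi_1'))$. By the projection formula and the norm relation, $\xi\equiv u\,e\,\kappa\cup z(\psi_1')\bmod p^n$ for a unit $u$. On the other hand, $e\xi$ comes from the finitely generated module $H^2(G,\cO(\chi))$, and it lies in $C$ after inverting $p$. So there is a nonzero $d\in\cO$, independent of $n$ and $\lambda$, such that
\[
d\xi=\sum a_i\,z(\psi_i)\cup z(\psi_i')\qquad\text{with }a_i\in\cO .
\]
Hence $due\,\kappa-\sum a_iz(\psi_i)$ lifts to a class $\tilde\kappa\in H^1(K,V/p^n)$ unramified outside $p\lambda$.

Apply the reciprocity law to $\tilde\kappa\cup\tilde y$. Only $\lambda$ contributes, so $\tilde\kappa(\iota)$ and $\tilde y(g)$ pair to zero modulo $p^n$. The vector $\tilde\kappa(\iota)$ is fixed by $g$, and the classes $z(\psi_i)$ are unramified at $\lambda$. Thus \eqref{eq:coinv} gives
\[
d\,e\,d_1\,z(\psi_1)(g)\equiv0\pmod{p^n}.
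\]
The left side is nonzero and independent of $n$, which is a contradiction.
\end{proof}

\subsection{Derivations and end of proof of main result}
The completed group algebra of $\Pi$ over $\cE$ is $\cE\langle\langle x,y\rangle\rangle$. We choose the Lie generators $x,y$ so that $t\in\Pi^{\mathrm{ab}}$ has logarithm $\chi_1(t)x+\chi_2(t)y$, and so that $z=[x,y]$ is a scalar multiple of $\log z_0$. This is possible by successive approximation, since every Lie element of degree at least two has the form $[x,a]+[y,b]$.

Let $\mathcal J$ be the closed ideal generated by $z$. By the Koszul resolution, $\mathcal J/\mathcal J^2$ is the free complete $\cE[[x,y]]$-bimodule on $z$. Since $\mathcal J$ is free as a one-sided module, the associated graded ring is the tensor algebra of this bimodule. It is thus the ring $R$ of \S\ref{3.1}, completed in each depth, which we denote by $\widehat R$.

For $\sigma\in D^l$, the operator $\sigma-1$ induces a derivation $\delta_\sigma$ of $\widehat R$ of depth $l$ that kills $z$. This defines a $G_K$-equivariant homomorphism of Lie algebras on $\bigoplus D^l/D^{l+1}$.

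\begin{lemma}\label{lem:der}
Let $\sigma\in G_l$ with $l\in\{1,2\}$. Then $\delta_\sigma=\partial_{\psi_\sigma}-\ad\psi_\sigma$ for a series $\psi_\sigma\in\widehat R_l$ that is invariant under translation and under $W$. If $l=1$, then up to a fixed nonzero constant
\[
\psi_\sigma=\int_{O_p}\exp\bigl(\chi_1(t)(s_0-s_1)+\chi_2(t)(h_0-h_1)\bigr)\,d\mu_\sigma(t).
\]
If $l=2$, then $\psi_\sigma$ is alternating.
\end{lemma}
\begin{proof}
Let $\psi=\psi_\sigma$ be the image of $\mu_\sigma$ or $\nu_\sigma$ under the map $\Pi'(l)/\Pi'(l+1)\to\widehat R_l$, $g\mapsto g-1$. The image of $z_t$ is a fixed multiple of the displayed exponential. This gives the formula and the translation invariance. By \eqref{eq:cocycle}, $\delta_\sigma$ sends the image of $\gamma_t$ to $[\gamma_t,\psi]$, so $\delta_\sigma=\partial_\psi-\ad\psi$. By our choice of $E$, an inertia group outside $p$ acts on $\widehat R$ through all of $W$. It acts trivially on $G$, so $\psi$ is $W$-invariant.

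Let $l=2$. Since $\nu_\sigma$ is alternating and $\psi$ is even, $\psi(\bs_2,\bs_1,\bs_0)=-\psi(\bs_0,\bs_1,\bs_2)$. Lift $\psi$ to $\tilde\psi\in\mathcal J^2$. Write $\sigma x=x+[x,\tilde\psi]+a$ and $\sigma y=y+[y,\tilde\psi]+b$ with $a,b\in\mathcal J^3$. Then $\sigma z=z$ gives
\[
[z,\psi]+[a,y]+[x,b]=0\qquad\text{in }\widehat R_3 .
\]
Setting $\bs_3=\bs_0$ shows that $\psi$ is cyclically invariant. So it is alternating.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call $(a,b)$ \emph{exceptional} if $a\equiv b\bmod w$ and $\chi^{(a+2,b+2)}(f)=0$. As letters of depth two, take a basis of the alternating translation-invariant polynomials in each exceptional bidegree. By Proposition \ref{prp:Iw}(3), there are finitely many in each $h$-degree.

Define a Lie algebra homomorphism $F\mapsto\bar F$ from $\mathcal L$ to the completion of $T$, as follows. For $\sigma\in M$, let $\bar\sigma$ be the expansion of $\psi_\sigma$ in letters of depth one. For $\tau\in\At$, define $\bar\tau$ one bidegree at a time. If $(a,b)$ is exceptional, expand the $(a,b)$-part of $\psi_{\tilde\tau}$ in letters of depth two. Otherwise take the $(a,b)$-part of the image of $f\tilde\tau\in\bigwedge^2M$, divided by $\chi^{(a+2,b+2)}(f)$.

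The group $\Gamma$ acts on the $(a,b)$-part of $R_2$ by $\chi^{(a+2,b+2)}$. So Lemma \ref{lem:der} shows that $\partial_{\bar F}-\delta_F$ is an inner derivation for every generator $F$ of $\mathcal L$, and hence for every $F\in\mathcal L$.

Now let $F\in\mathcal L_k$ map to zero in $D^k/D^{k+1}$. Then $\partial_{\bar F}=\ad g$ for some $g\in\widehat R_k$. Since $\partial_{\bar F}$ kills $x$, we have $(s_0-s_k)g=0$, so $g=0$. Therefore every homogeneous part of $\bar F$ lies in $\cK$.

Embed $\mathcal L$ in the completed tensor algebra of $M\oplus\At$, and write $F=\sum_IF_I$. Here $I$ runs over the subsets of $\{1,\dots,k-1\}$ with no two consecutive elements, and $F_I$ has a factor $\At$ at the positions $i,i+1$ for each $i\in I$. Apply $j$ to the factors $M$ and $r$ to the factors $\At$, obtaining $\widetilde F_I\in\Lambda^{\widehat\otimes k}$. Let $f_i\in\Lambda^{\widehat\otimes k}$ be $f$ acting diagonally on the positions $i,i+1$. Put
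\[
\Phi=\sum_I\widetilde F_I\prod_{i\notin I}f_i .
\]

We claim that $\Phi=0$. Fix $b_1,\dots,b_k\ge0$, and take large integers $a_i\equiv b_i\bmod w$. Consider the word in letters of depth one with bidegrees $(a_i,b_i)$. By Theorem \ref{thm:rel}, its coefficient in $\bar F$ is zero. By ($\theta2$), a moment of $\mu_\sigma$ of positive degree over $O_p^\times$ is the same moment over $O_p$ times an Euler factor independent of $\sigma$. So the value of $\Phi$ at the character $(\chi^{(a_i+1,b_i+1)})_i$ is a multiple of that coefficient, and it vanishes. Adding $n!$ to each $a_i$ and letting $n\to\infty$ removes the requirement that the $a_i$ be large. Polynomials are dense in the continuous functions, so $\Phi=0$.

Suppose that $F\neq0$, and choose $I$ maximal under inclusion with $F_I\ne0$. Every other nonzero term of $\Phi$ is divisible by some $f_i$ with $i\in I$. Hence
\[
\widetilde F_I\prod_{i\notin I}f_i\equiv0\pmod{(f_i)_{i\in I}}.
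\]
An automorphism of $\Gamma^k$ turns $f_1,\dots,f_{k-1}$ into copies of $f$ in distinct tensor factors. Since $\Lambda/f$ has no $p$-torsion, each $f_i$ with $i\notin I$ is a non-zero-divisor modulo $(f_i)_{i\in I}$. Thus $\widetilde F_I\equiv0$ modulo this ideal.

Finally, the map that sends $F_I$ to this residue class is a tensor product of copies of $j\colon M\to\Lambda$ and of $\At\to(\Lambda\hot\Lambda)/f$. By Propositions \ref{prp:Iw} and \ref{prp:pole}, these are injections between compact $\Z_p$-modules without $p$-torsion. Their completed tensor product is therefore injective. So $F_I=0$, which is a contradiction.
\end{proof}

\appendix
\section{The characteristic element of the torsion submodule}

We prove Proposition \ref{prp:Iw}(3).

Suppose first that $p\le3$. Then $K(p)$ is $K$ or $\Q(\mu_{12})$. It contains $\mu_p$, has class number one, and has a single prime above $p$. So $\Gal(\Omega/K(p))$ is a free pro-$p$ group \cite[(10.7.13)]{NSW}. Therefore $A$ embeds in a free module, and $\At=0$.

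From now on $p\ge5$. Put $\mathbb H=\varprojlim_nH^2(O_{K(p^n)}[1/p],\Z_p)$. The homology of $G_1$ is computed by a complex $P_2\hookrightarrow P_1\to P_0$ of finitely generated projective $\Lambda$-modules. The torsion of $P_1/P_2$ is $\At$, and $\mathbb H=\mathrm{Ext}^1_\Lambda(P_1/P_2,\Lambda)$. So $f$ generates the characteristic ideal of $\mathbb H$, up to the involution of $\Lambda$. By Kummer theory, $\mathbb H(1)$ is pseudo-isomorphic to the limit of the $p$-parts of the class groups of the rings $O_{K(p^n)}[1/p]$.

\subsection*{Split primes}
Let $p=\mathfrak p\bar{\mathfrak p}$, and let $\gamma$ generate $\Gal(K(p^\infty)/K(p)K(\mathfrak p^\infty))$. Gillard \cite{Gi} and Schneps \cite{Sc} proved that the $\mathfrak p$-ramified Iwasawa module of $K(p)K(\mathfrak p^\infty)$ is finitely generated over $\Z_p$. So the class groups in this tower have bounded $p$-rank. The number of primes above $p$ is also bounded. Hence $\mathbb H/(p,\gamma-1)$ is finite, and $f\notin(p,\gamma-1)$ on every component. In particular $\Lambda/f$ has no $p$-torsion. Fixing $b$ fixes the value of $\gamma$, and leaves a nonzero power series in one variable on each component. Such a series has finitely many zeros.

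\subsection*{Inert primes}
Suppose that $\chi^{(a,b)}(f)=0$ for a fixed $b$ and infinitely many $a$ in one class modulo $p^2-1$. On that class, the value is given by a power series in $a$ that converges on $\Z_p$, so it vanishes identically. Then a nonzero measure on $1+pO_p$ kills all polynomials in $\chi_1$. This is impossible, since $\chi_1$ is injective and these polynomials are therefore dense in the continuous functions.

It remains to show that $p$ does not divide $f$ on any component. We adapt Sinnott's method \cite{Si}, as Gillard and Schneps did for split primes. Let $\mathcal U$ be the limit under norms of the $p$-completed global units of the fields $K(p^n)$. It has rank one and no $p$-torsion. Rubin \cite[Theorem 4.1]{Ru1} proved that the characteristic ideal of the limit of the class groups divides that of $\mathcal U$ modulo the elliptic units.

Put $u=(u_n)$, where $u_n={}_c\theta(1/p^n)$ and $c>1$ is prime to $6p$. Then $(\gamma-1)u$ is an elliptic unit for every $\gamma\in\Gamma$. Suppose that $p$ divides $f$ on the component with idempotent $e_0$. By Rubin's theorem, on a corresponding component $e\Lambda$ we have $g\,eu\in p\,\mathcal U$ for some $g$ prime to $p$. The Kummer map of $eu$ on $A$ takes values in a free $\Lambda$-module, so it vanishes modulo $p$. Thus each $eu_n$ becomes a $p$-th power in $K(p^\infty)$. The corestriction maps between the groups $H^1(\Gal(K(p^\infty)/K(p^n)),\mu_p)$ are zero. Hence $eu_n$ is already a $p$-th power in $K(p^n)$.

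Choose $E$ with good reduction $\tilde E$ at $p$; this does not change $u$. Write $e\equiv\sum n_\delta\delta\bmod p$ with integers $n_\delta$, where $\delta$ runs over representatives of $\mu_{p^2-1}/W$. Let $Y$ be a parameter on the formal group of $E$, a Lubin--Tate group over $O_p$. The series $\prod{}_c\theta([\delta]Y)^{n_\delta}$ is a power of $Y$ times a unit. Its value at a uniformizer of each layer of the totally ramified Lubin--Tate tower is a $p$-th power in that layer. So its reduction modulo $p$ is a $p$-th power. Taking logarithmic derivatives gives
\begin{equation}\label{eq:Sin}
\sum_\delta n_\delta\,\delta\,q([\delta]Y)=0\qquad\text{in }\mathbb F_{p^2}((Y)).
\end{equation}
Here $q$ is $d\log{}_c\theta$ divided by an invariant differential. It is a rational function on $\tilde E$ with poles at the nonzero points of $\tilde E[c]$.

Let $\mathcal A$ be the Zariski closure of the formal subgroup $([\delta]Y)_\delta$ in a power of $\tilde E$ over $\bar{\mathbb F}_p$. It is an abelian subvariety, each projection $\mathrm{pr}_\delta\colon\mathcal A\to\tilde E$ is surjective, and \eqref{eq:Sin} holds on $\mathcal A$. The poles of $q\circ\mathrm{pr}_\delta$ are translates of the reduced identity component of $\Ker\mathrm{pr}_\delta$. Some $n_\delta$ is prime to $p$, and the corresponding poles must cancel. So two distinct representatives $\delta,\delta'$ give the same identity component.

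It follows that $\delta'/\delta$ lies in $\End(\tilde E)\otimes\Q$. It commutes with $K$, so it lies in $K$. Being a root of unity, it lies in $W$. This contradicts the choice of representatives, and the proof is complete.

\begin{thebibliography}{LSSW}
\bibitem[AI]{AI} G. Anderson and Y. Ihara, \emph{Pro-$l$ branched coverings of $\mathbf P^1$ and higher circular $l$-units}, Ann. of Math. 128 (1988).
\bibitem[As]{As} M. Asada, \emph{Two properties of the filtration of the outer automorphism groups of certain groups}, Math. Z. 218 (1995).
\bibitem[Br1]{Br1} F. Brown, \emph{Mixed Tate motives over $\Z$}, Ann. of Math. 175 (2012).
\bibitem[Br2]{Br2} F. Brown, \emph{Zeta elements in depth 3 and the fundamental Lie algebra of a punctured elliptic curve}, arXiv:1504.04737.
\bibitem[De]{De} P. Deligne, \emph{Le groupe fondamental unipotent motivique de $\mathbf G_m-\mu_N$, pour $N=2,3,4,6$ ou $8$}, Publ. Math. IH\'ES 112 (2010).
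\bibitem[dS]{dS} E. de Shalit, \emph{Iwasawa theory of elliptic curves with complex multiplication}, Academic Press, 1987.
\bibitem[Gi]{Gi} R. Gillard, \emph{Fonctions $L$ $p$-adiques des corps quadratiques imaginaires et de leurs extensions ab\'eliennes}, J. Reine Angew. Math. 358 (1985).
\bibitem[Go1]{Go1} A. B. Goncharov, \emph{The dihedral Lie algebras and Galois symmetries of $\pi_1^{(l)}(\mathbb P^1-(\{0,\infty\}\cup\mu_N))$}, Duke Math. J. 110 (2001).
\bibitem[Go2]{Go2} A. B. Goncharov, \emph{Euler complexes and geometry of modular varieties}, arXiv:math/0510310.
\bibitem[HM]{HM} R. Hain and M. Matsumoto, \emph{Weighted completion of Galois groups and Galois actions on the fundamental group of $\mathbb P^1-\{0,1,\infty\}$}, Compositio Math. 139 (2003).
\bibitem[Is1]{Is1} S. Ishii, \emph{On the kernels of the pro-$p$ outer Galois representations associated to once-punctured CM elliptic curves}, arXiv:2312.04196.
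\bibitem[Is2]{Is2} S. Ishii, \emph{On graded Lie algebras associated to once-punctured elliptic curves with complex multiplication}, arXiv:2602.00615.
\bibitem[Ka]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[LSSW]{LSSW} E. Lecouturier, R. Sharifi, S.-C. Shih and J. Wang, \emph{Eisenstein cocycles for imaginary quadratic fields}, arXiv:2504.19125.
\bibitem[MS]{MS} W. McCallum and R. Sharifi, \emph{A cup product in the Galois cohomology of number fields}, Duke Math. J. 120 (2003).
\bibitem[Na]{Na} H. Nakamura, \emph{On exterior Galois representations associated with open elliptic curves}, J. Math. Sci. Univ. Tokyo 2 (1995).
\bibitem[NQD]{NQD} T. Nguyen Quang Do, \emph{Formations de classes et modules d'Iwasawa}, in Lecture Notes in Math. 1068, Springer, 1984.
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
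\bibitem[NT]{NT} H. Nakamura and H. Tsunogai, \emph{Some finiteness theorems on Galois centralizers in pro-$l$ mapping class groups}, J. Reine Angew. Math. 441 (1993).
\bibitem[Ru1]{Ru1} K. Rubin, \emph{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields}, Invent. Math. 103 (1991).
\bibitem[Ru2]{Ru2} K. Rubin, \emph{Euler systems}, Ann. of Math. Studies 147, Princeton, 2000.
\bibitem[Sc]{Sc} L. Schneps, \emph{On the $\mu$-invariant of $p$-adic $L$-functions attached to elliptic curves with complex multiplication}, J. Number Theory 25 (1987).
\bibitem[Sh]{Sh} R. Sharifi, \emph{Relationships between conjectures on the structure of pro-$p$ Galois groups unramified outside $p$}, in Proc. Sympos. Pure Math. 70, 2002.
\bibitem[Si]{Si} W. Sinnott, \emph{On the $\mu$-invariant of the $\Gamma$-transform of a rational function}, Invent. Math. 75 (1984).
\bibitem[SV]{SV} R. Sharifi and A. Venkatesh, \emph{Eisenstein cocycles in motivic cohomology}, Compos. Math. 160 (2024).
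\end{thebibliography}

\end{document}
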